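\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\curl}{\nabla\times}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\title{Boundary Measurements Stably Determine Electromagnetic Coefficients with H\"older Exponent above One Half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Cauchy data of the time-harmonic Maxwell equations, at one frequency and on a Lipschitz domain, determine the permittivity, the conductivity and the permeability when these are H\"older continuous of any order $\alpha>1/2$. The determination is logarithmically stable in the uniform norm.
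\end{abstract}

\section*{Introduction}

Consider an isotropic body occupying a bounded Lipschitz domain $\Omega\subset\R^3$, with permittivity $\varepsilon$, conductivity $\sigma$ and permeability $\mu$. Fix a frequency $\omega>0$ and put $\gamma=\varepsilon+i\sigma/\omega$. The electric and magnetic fields obey
\begin{equation}\label{ME}
\curl H+i\omega\gamma E=0,\qquad \curl E-i\omega\mu H=0 .
\end{equation}
Let $TH(\partial\Omega)$ be the space of tangential traces of $H(\mathrm{curl};\Omega)$, with the quotient norm. The measurements form the \emph{Cauchy data set} $C(\mu,\gamma)\subset TH(\partial\Omega)^2$. It consists of the pairs $(\nu\times E,\nu\times H)$ produced by solutions of \eqref{ME}, where $\nu$ is the outer normal.

Caro \cite{C} proved that this set determines $\mu$ and $\gamma$ with logarithmic stability. He assumed more than two derivatives of the coefficients, and took as a hypothesis that their values and gradients on $\partial\Omega$ are stable. The system \eqref{ME} contains no derivative of the coefficients, so one would like to know how many are really needed. We show that any H\"older exponent above $1/2$ is enough.

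\begin{definition}
The distance between two Cauchy data sets is
\[
\delta(C_1,C_2)=\max_{j\ne k}\ \sup\{\operatorname{dist}(\mathbf c,C_j):\mathbf c\in C_k,\ \|\mathbf c\|_{TH(\partial\Omega)^2}=1\}.
\]
\end{definition}

The distance in \cite{C} normalizes only the electric trace, and it dominates this one.

\begin{definition}
Let $1/2<\alpha<1$ and $M\ge1$. The pair $\mu,\gamma$ is \emph{admissible} if
\[
\mu\ge M^{-1},\qquad \operatorname{Re}\gamma\ge M^{-1},\qquad
\|\mu\|_{C^{\alpha}(\overline\Omega)}+\|\gamma\|_{C^{\alpha}(\overline\Omega)}\le M .
\]
\end{definition}

\begin{theorem}\label{th}
Let $\Omega$ be a bounded Lipschitz domain, $\omega>0$ and $1/2<\alpha<1$. There are constants $\lambda=\lambda(\alpha)>0$ and $C=C(\Omega,\omega,\alpha,M)$ with the following property. If two admissible pairs have Cauchy data sets $C_1,C_2$ with $\delta(C_1,C_2)\le1/2$, then
\[
\|\gamma_1-\gamma_2\|_{L^\infty(\Omega)}+\|\mu_1-\mu_2\|_{L^\infty(\Omega)}\le C\,|\log\delta(C_1,C_2)|^{-\lambda}.
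\]
\end{theorem}

\begin{corollary}
Let $\varepsilon_j>0$, $\mu_j>0$ and $\sigma_j$ belong to $C^\alpha(\overline\Omega)$ for some $\alpha>1/2$. If $C(\mu_1,\gamma_1)=C(\mu_2,\gamma_2)$ at one frequency, then $\varepsilon_1=\varepsilon_2$, $\sigma_1=\sigma_2$ and $\mu_1=\mu_2$.
\end{corollary}

The coefficients need not be close to constants or known on the boundary, and the frequency may be resonant. Interpolation with an $H^2$ bound gives the $H^1$ estimate of \cite{C}, with another exponent $\lambda$ and without the boundary hypothesis.

The problem was posed in \cite{SIC}. Uniqueness for regular coefficients is due to Ola, P\"aiv\"arinta and Somersalo \cite{OPS,OS}. Caro and Zhou \cite{CZ} reached $C^1$ coefficients and Pichler \cite{P} reached Lipschitz ones. We know of no result in the literature for \eqref{ME} with less than one derivative.

For the scalar conductivity equation, uniqueness and stability go back to \cite{SU,A}, and the Lipschitz class was reached in \cite{HT,CR}. Recent preprints go below it by averaging trace norms. Liu \cite{L} treats $\alpha>0.8146\ldots$ in three dimensions. Chen, Jiang, Liu and Tao \cite{CJLT} treat $\alpha>\sqrt3-1$ and announce $\alpha>11/16$ in three dimensions. For the same equation, unique continuation holds at $\alpha=1/2$ \cite{L}, uniqueness fails for bounded measurable coefficients \cite{O2}, and a logarithmic modulus cannot be improved \cite{M}. Theorem \ref{th} reaches, for the full Maxwell system, a lower exponent than those of \cite{L,CJLT}. We do not treat $\alpha\le1/2$ or partial data, and we have not optimized $\lambda$.

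The proof does not recover a Fourier transform from exponentially growing solutions. We construct a kernel $K(x,y)$ which, away from the diagonal and up to small errors, solves the second system in $x$ and the first in $y$. It agrees with a Green kernel when $x$ is far from $\Omega$. At first $K$ could have an essential singularity on the diagonal. The difference of its two equations is ultrahyperbolic, and we use it to gain one derivative along the diagonal. When $\alpha>1/2$ this gain absorbs the gradients of the coefficients and shows that $K$ is no more singular than a Green kernel. The map that $K$ induces between solutions is then multiplication by a matrix, and this matrix has to be the identity.

The idea of continuing a mixed Green kernel to obtain a local transfer between two equations is one we recall from the work \cite{O1} on smooth metrics. No result of that work is used. Convexified Carleman weights were applied to rough coefficients in \cite{CR,L}, and smoothing the coefficients at the scale of the large parameter appears in \cite{PPU}. We also use Alessandrini's singular solutions \cite{A2}, H\"ormander's commutator method \cite{H} and Young's product \cite{Y}.

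Section \ref{s1} rewrites \eqref{ME} as a second order system and constructs Green operators with exponential weights. Section \ref{s2} removes the boundary, constructs and estimates $K$, and proves Theorem \ref{th}. Three auxiliary lemmas are proved in the appendix.

\section{Preliminaries}\label{s1}

We write $u=(E,H)$ and
\[
\D(E,H)=(\curl H,\curl E),\qquad c=i\omega\operatorname{diag}(\gamma I_3,-\mu I_3),\qquad L=\D+c .
\]
Then \eqref{ME} reads $Lu=0$, and a \emph{solution} is a square integrable $u$ with this property. The operator $L$ is formally symmetric for the bilinear pairing $\langle u,v\rangle=\int u\cdot v$, and transposes refer to this pairing. For a scalar $\chi$,
\[
L(\chi u)=\chi Lu+\D(\nabla\chi)u,\qquad \D(a)(E,H)=(a\times H,a\times E).
\]

Let $B_R$ be the ball of radius $R$ about the origin, and let $B=B_7$. After a dilation, $\overline\Omega\subset B_1$. A \emph{medium} is a pair of coefficients on $\R^3$ that equal $1$ outside $B_{3/2}$ and are admissible with a bound depending only on $M$ and $\Omega$. Every admissible pair extends to a medium. Constants may depend on $\Omega,\omega,\alpha,M$. We fix $s\in(1/2,\alpha)$. In any dimension, $\vartheta$ is a smooth radial probability density supported in the unit ball, and $\vartheta_\varrho$ is its dilate to radius $\varrho$.

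Solutions are H\"older continuous by Lemma \ref{reg}. We shall use the following consequence. Let $O,O'$ be balls of radius $\rho\le1$, and let $\mathcal A:L^2(O')\to L^2(O)$ be bounded. Suppose that $\mathcal A$ takes values in the solutions for one medium, and $\mathcal A^t$ in the solutions for another. Then $\mathcal A$ has a kernel that is a solution in each variable. Applying Lemma \ref{reg} in $x$ and then in $y$ gives, on the product of the concentric half balls,
\begin{equation}\label{kernel}
\sup|\mathcal A(x,y)|+\rho^\alpha[\mathcal A]_{C^\alpha}\le C\rho^{-3}\|\mathcal A\| .
\end{equation}

\subsection{Maxwell's equations as a second order system}

Let $\W$ be the space of distributions $V_0+\sum_j\partial_jV_j$ with $V_0\in L^\infty$ and $V_j\in C^s$. Its norm is the infimum of $\|V_0\|_\infty+\sum\|V_j\|_{C^s}$. Since $s>1/2$, the product of an element of $\W$ and a $C^s$ function is well defined and depends continuously on both (Lemma \ref{young}).

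\begin{lemma}\label{second}
Given a medium and $\eta>0$, there is a smooth diagonal matrix $\Theta$, with $\Theta^{\pm1}$ bounded in $C^2$ by $C_\eta$, such that $Y=\Theta u$ satisfies
\[
\Delta Y=\dv(W'Y)+W''Y
\]
for every solution $u$. The arrays $W',W''$ do not depend on $u$ and have entries in $\W$. Moreover $\|W'\|_\W\le\eta$, $\|W''\|_\W\le C_\eta$, and $W'=0$ outside $B_2$.
\end{lemma}

\begin{proof}
Put $a=\log\gamma$ and $b=\log\mu$, and let $a^\flat,b^\flat$ be their convolutions with $\vartheta_\varrho$. From $\dv(\gamma E)=0$ we get $\dv E=-\nabla a\cdot E$, by approximating $\gamma$ in $C^s$ with smooth functions. Hence
\[
\Delta E=-\nabla(\nabla a\cdot E)-i\omega\curl(\mu H).
\]
We have $\nabla(\nabla a^\flat\cdot E)=(\nabla a^\flat\cdot\nabla)E+\nabla a^\flat\times(\curl E)+(\nabla^2a^\flat)E$. The curls of $E$ and $H$ are bounded multiples of $u$. Therefore
\[
\Delta E+(\nabla a^\flat\cdot\nabla)E=-\nabla\big(\nabla(a-a^\flat)\cdot E\big)-i\omega\curl\big((\mu-e^{b^\flat})H\big)+V u,
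\]
with a matrix $V$ bounded by $C_\varrho$. After multiplication by $e^{a^\flat/2}$, the left side is $\Delta(e^{a^\flat/2}E)$ up to a bounded multiple of $E$. On the right we move this factor inside the outer derivatives, which produces terms of the form $W''Y$.

Treat $H$ in the same way and take $\Theta=\operatorname{diag}(e^{a^\flat/2}I_3,e^{b^\flat/2}I_3)$. Then $\|W'\|_\W\le C\varrho^{\alpha-s}$, and it remains to choose $\varrho$ small.
\end{proof}

\subsection{Green operators with exponential weights}

\begin{lemma}\label{carl}
There is $\tau_0\ge4$ such that, for $p\in\R^3$ with $|p|\ge\tau_0$ and $u\in H_0(\mathrm{curl};B)^2$,
\[
\|e^{p\cdot x}u\|_{L^2}\le e^{C|p|^{2-2\alpha}}\|e^{p\cdot x}Lu\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Put $\tau=|p|$, $t=p\cdot x/\tau$ and $\phi=\tau t+mt^2/2$, where $m=C_0\tau^{2-2\alpha}$. As $\alpha>1/2$, we have $\tau/2\le\phi'\le2\tau$ on $B_8$ for large $\tau$. The symmetric and antisymmetric parts of $e^\phi\Delta e^{-\phi}$ have commutator $4m(\phi'^2-\partial_t^2)$. Hence
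\[
\tau m^{1/2}\|e^\phi v\|\le C\|e^\phi\Delta v\|,\qquad v\in C_c^\infty(B_8).
\]
Extend $u$ by zero. Suppose that $\Delta u$ is a sum of second derivatives of functions $F_2$ and first derivatives of functions $F_1$. Apply the last inequality to $v=\vartheta_{1/\tau}*u$, and estimate $u-v$ by Lemma \ref{moll}. This gives
\begin{equation}\label{neg}
\|e^\phi u\|\le Cm^{-1/2}\big(\tau\|e^\phi F_2\|+\|e^\phi F_1\|\big).
\end{equation}

Let $Lu=f=(f_1,f_2)$ and $\gamma^\flat=\vartheta_{1/\tau}*\gamma$. The field $J=\gamma E-f_1/(i\omega)$ is divergence free, so
\[
\Delta E=\nabla\dv\big(E-J/\gamma^\flat\big)+\nabla\big(J\cdot\nabla(1/\gamma^\flat)\big)-\curl(i\omega\mu H+f_2).
\]
There is a similar formula for $H$. We may therefore take
\[
|F_2|\le C(\tau^{-\alpha}|u|+|f|),\qquad |F_1|\le C\tau^{1-\alpha}(|u|+|f|).
\]
For $C_0$ large, the terms containing $u$ are absorbed in \eqref{neg}. Finally $|\phi-p\cdot x|\le Cm$ on $B$.
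\end{proof}

A \emph{Green operator} is a bounded operator $G$ on $L^2(B)^6$ such that $LGf=f$ in $B$ for all $f$, and $GL\varphi=\varphi$ for all $\varphi\in H_0(\mathrm{curl};B)^2$. Its transpose is again a Green operator. The difference of two Green operators for the same medium takes values in the solutions, and so does the transpose of this difference.

\begin{lemma}\label{green}
For each $|p|\ge\tau_0$ there is a Green operator $G^p$ with
$\|e^{p\cdot x}G^pe^{-p\cdot x}\|\le e^{C|p|^{2-2\alpha}}$.
\end{lemma}

\begin{proof}
By Lemma \ref{carl}, $L$ is injective on $H_0(\mathrm{curl};B)^2$ and has closed range. Let $\Pi_p$ be the orthogonal projection onto this range in $L^2(B,e^{2p\cdot x}dx)$, and put $\Lambda_p=L^{-1}\Pi_p$. Then $\Lambda_p$ is a left inverse of $L$ and $\Lambda_{-p}^t$ is a right inverse. Both satisfy the stated bound. Take $G^p=\Lambda_p+\Lambda_{-p}^t(1-\Pi_p)$.
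\end{proof}

We write $G$ for the fixed operator $G^{\tau_0e_1}$. By \eqref{kernel}, its kernel satisfies $|G(x,y)|\le C|x-y|^{-3}$ for distinct $x,y\in B_5$.

\begin{lemma}\label{local}
Let $x_0\in B_3$ and $0<\rho\le1/4$. Let $Z=(\nabla h_1,\nabla h_2)$, where $h_1,h_2$ are harmonic polynomials of degree at most two with coefficients bounded by one. There is a solution $u$ in $B(x_0,4\rho)$ with
$\|u(x_0+\rho\,\cdot)-Z\|_{L^2(B_4)}\le C\rho^\alpha$.
\end{lemma}

\begin{proof}
Both components of $Z$ are curl free and divergence free. Choose a polynomial field $Z'$ with $\D Z'=-c(x_0)Z$. The field $u^0(x)=(Z+\rho Z')((x-x_0)/\rho)$ satisfies $Lu^0=O(\rho^\alpha)$ in the ball. Take $u=u^0-G(\mathbf 1_{B(x_0,4\rho)}Lu^0)$.
\end{proof}

\section{A log-type estimate}\label{s2}

We first turn the boundary measurements into an inequality for two media that agree outside $\Omega$. Write $\delta=\delta(C_1,C_2)$.

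\begin{lemma}\label{reduce}
There are two media, differing on $\Omega$ from the two given pairs by at most $C\delta$, such that $q=c_1-c_2$ is supported in $\overline\Omega$ and
\[
|\langle qu_1,u_2\rangle|\le C\delta\|u_1\|_{L^2(B)}\|u_2\|_{L^2(B)}
\]
whenever $L_ju_j=0$ in $B$.
\end{lemma}

\begin{proof}
Begin with any extensions of the given pairs to media. For solutions $u_j$ in $\Omega$,
\[
\langle(c_1-c_2)u_1,u_2\rangle_\Omega=\langle u_1,\D u_2\rangle_\Omega-\langle\D u_1,u_2\rangle_\Omega .
\]
The right side is a bounded function of the tangential traces. It vanishes when $u_1$ is replaced by a solution for the second pair. Hence
\begin{equation}\label{aless}
|\langle(c_1-c_2)u_1,u_2\rangle_\Omega|\le C\delta\|u_1\|_{L^2(\Omega)}\|u_2\|_{L^2(\Omega)} .
\end{equation}

Let $x_0\in\partial\Omega$, and let $y_0$ lie on the axis of an exterior cone at $x_0$, at a small distance $d$. Put
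\[
a=\curl\frac{e_1}{|x-y_0|},\qquad e=\curl a=\nabla\partial_1\frac1{|x-y_0|}.
\]
Then $\|e\|_{L^2(\Omega)}^2$ is comparable to $d^{-3}$. The field $u_j^0=(e,-i\omega\gamma_j(x_0)a)$ satisfies $\|L_ju^0_j\|_{L^2(\Omega)}\le Cd^{\alpha-3/2}$. So $u_j=u_j^0-G_j(\mathbf 1_\Omega L_ju_j^0)$ is a solution in $\Omega$, within $Cd^{\alpha-3/2}$ of $(e,0)$ in $L^2(\Omega)$. Inserting these solutions in \eqref{aless} gives
\[
|\gamma_1(x_0)-\gamma_2(x_0)|\le C(\delta+d^\alpha).
\]
Let $d\to0$, and argue in the same way for $\mu$. Both differences are then at most $C_1\delta$ on $\partial\Omega$.

With $g=\gamma_2-\gamma_1$, replace $\gamma_2$ by $\gamma_1+(1-C_1\delta/|g|)_+\,g$ in $\Omega$ and by $\gamma_1$ outside. Do the same for $\mu_2$. The result is a medium $\tilde c_2$ with $|\tilde c_2-c_2|\le C\delta$ on $\Omega$. If $\tilde u_2$ is a solution for it, then $\tilde u_2-G_2\mathbf 1_\Omega(c_2-\tilde c_2)\tilde u_2$ is a solution for $c_2$ in $\Omega$. Thus \eqref{aless} persists for $\tilde c_2$, which we rename $c_2$.
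\end{proof}

Theorem \ref{th} is now a consequence of the next statement.

\begin{proposition}\label{main}
Let two media be given, with $q=c_1-c_2$ supported in $\overline{B_1}$, and let $0<\epsilon\le1/2$. Suppose that
\begin{equation}\label{hyp}
|\langle qu_1,u_2\rangle|\le\epsilon\|u_1\|_{L^2(B)}\|u_2\|_{L^2(B)}
\end{equation}
whenever $L_ju_j=0$ in $B$. Then $\|q\|_\infty\le C|\log\epsilon|^{-\lambda}$.
\end{proposition}

The rest of the section is devoted to its proof. Put
\[
\tau=c_0|\log\epsilon|,\qquad r_0=\tau^{1/2-\alpha}.
\]
The constant $c_0>0$ is so small that the finitely many errors $\epsilon e^{C\tau}$ below are at most $e^{-\tau}$. We may assume that $\tau$ is large. A quantity is \emph{negligible} if it is $O(\tau^{-k})$ for every $k$. Since $\alpha>1/2$, the product $\tau r_0$ exceeds $\tau^{2-2\alpha}$ by a positive power of $\tau$.

\subsection{Construction of a mixed kernel}

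If $G',G''$ are Green operators for $L_2$ and $L_1u=0$ in $B$, then \eqref{hyp} and duality give
\begin{equation}\label{swap}
\|(G'-G'')qu\|\le\epsilon\|G'-G''\|\,\|u\| .
\end{equation}
Also $L_2(1+G'q)u=L_1u=0$. Hence the operator
\[
K^p=(1+G_2q)(G_1-G_1^p)
\]
has a kernel that solves $L_2$ in $x$ and $L_1$ in $y$ on all of $B\times B$. From now on $x,y\in B_5$ and $z=x-y$.

\begin{lemma}\label{Kp}
If $\tau_0\le|p|,|p'|\le\tau$, then
\begin{equation}\label{diff}
|(K^p-K^{p'})(x,y)|\le\exp\big(-p\cdot z+C|p-p'|+C(|p|+|p'|)^{2-2\alpha}\big)+e^{-\tau}.
\end{equation}
The same bound holds for the $C^\alpha$ seminorm on the ball of radius $1/(2|p|)$ about $(x,y)$. If $|p|=\tau$, $|x|\ge2$ and $|z|\ge r_0$, then
\begin{equation}\label{anchor}
|(K^p-G_1)(x,y)|\le\exp(-p\cdot z+C\tau^{2-2\alpha})+Ce^{-\tau}.
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
K^p-K^{p'}=(1+G_2^pq)(G_1^{p'}-G_1^p)+(G_2-G_2^p)q(G_1^{p'}-G_1^p).
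\]
The kernel of each term is a solution in both variables. By Lemma \ref{green}, the first term, conjugated by $e^{p\cdot x}$, has norm at most $\exp(C|p-p'|+C(|p|+|p'|)^{2-2\alpha})$. By \eqref{swap}, the second has norm at most $\epsilon e^{C\tau}$. Now use \eqref{kernel} with $\rho=1/|p|$.

For \eqref{anchor}, write $K^p-G_1=-G_1^p+G_2q(G_1-G_1^p)$. The first term is estimated by Lemma \ref{green} and \eqref{kernel}. In the second, \eqref{swap} lets us replace $G_2$ by $G_2^{p_1}$, where $p_1=40\tau x/|x|$. As $q$ is supported in $\overline{B_1}$, the operator $\mathbf 1_{B(x,1/4)}G_2^{p_1}q$ has norm at most $e^{-29\tau}$. Also $\|G_1-G_1^p\|\le e^{15\tau}$. Another use of \eqref{kernel} ends the proof.
\end{proof}

Fix finitely many unit vectors $\theta_\nu$, and a smooth partition of unity $\chi_\nu$ on the unit sphere with $\chi_\nu$ supported in $\{\theta:\theta\cdot\theta_\nu>9/10\}$. Define
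\[
K_\nu=K^{\tau\theta_\nu},\qquad K(x,y)=\sum_\nu\chi_\nu(z/|z|)K_\nu(x,y).
\]

\begin{proposition}\label{K}
The following statements hold for $|z|\ge r_0$.
\begin{itemize}
\item[(a)] On the support of $\chi_\nu(z/|z|)$, the difference $K-K_\nu$ is negligible in $C^\alpha$. In particular $L_{2,x}K$ and $L_{1,y}K$ are negligible in $L^\infty$.
\item[(b)] For each fixed $\rho>0$, the kernel $K$ is bounded in $C^\alpha$ on $|z|\ge\rho$, uniformly in $\tau$.
\item[(c)] For $|x|\ge2$, the difference $K-G_1$ is negligible in $L^\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that $\theta\cdot z\ge|z|/2$ for $\theta=\theta_\nu$ and $\theta=\theta_{\nu'}$. This inequality then holds along the arc that joins them. Divide the arc into $O(1/r_0)$ steps of length at most $c\,r_0$, with $c$ small. By \eqref{diff}, each step changes $K^{\tau\theta}$ by at most $e^{-\tau r_0/4}+e^{-\tau}$, and likewise for the local H\"older seminorms. This proves (a), because the derivatives of the $\chi_\nu$ sum to zero.

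For (b), pass from $\tau_0\theta_\nu$ to $\tau\theta_\nu$ in steps of length at most one. By \eqref{diff}, the $j$th step costs at most $\exp(-j\rho/2+Cj^{2-2\alpha})+C\tau e^{-\tau}$ in $C^\alpha$, and these numbers have a bounded sum. Part (c) follows from \eqref{anchor}.
\end{proof}

\subsection{Two ultrahyperbolic estimates}

Put $X=(x+y)/2$ and $\Box=\nabla_X\cdot\nabla_z$, so that $\Delta_x-\Delta_y=2\Box$. For a weight $w$ and a set $I\subset(0,1]$, let $\|U\|_{w,I}$ be the $L^2$ norm of $wU$ over $X\in\R^3$, $|z|\in I$. We omit $w$ when $w=1$.

In this subsection $U$ is supported in $|X|\le5$ and
\begin{equation}\label{pair}
\Delta_xU=\dv_xF_1'+F_1'',\qquad \Delta_yU=\dv_yF_2'+F_2''.
\end{equation}
We write $F'=(F_1',F_2')$ and $F''=(F_1'',F_2'')$. The functions $U$, $\nabla_XU$, $F'$, $F''$ are square integrable and supported in $|X|\le5$ on the ranges of $|z|$ considered.

The first lemma uses ellipticity to remove the derivatives from the right sides of \eqref{pair}.

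\begin{lemma}\label{sharp}
Let $\ell=\ell(|z|)$ be smooth, with $0<\ell\le1$ and $|\ell'|\le1/10$. Suppose that, for $|X|\le8$, the values of $w$ at points within distance $\ell$ are comparable. Let $I'\subset J$ be intervals such that $[t-\ell(t),t+\ell(t)]\subset J$ for $t\in I'$. There is a smooth $U^\sharp$, supported in $|X|\le6$, such that
\[
\|\ell^{-1}(U-U^\sharp)\|_{w,I'}+\|\nabla_X(U-U^\sharp)\|_{w,I'}+\|\ell\,\Box U^\sharp\|_{w,I'}
\le C\big(\|F'\|_{w,J}+\|\ell F''\|_{w,J}\big).
\]
\end{lemma}

\begin{proof}
Let $U_j=\vartheta_{2^{-j}}*U$, the convolution being in $(x,y)\in\R^6$. Choose a partition of unity $\zeta_j(|z|)$, with $\zeta_j$ supported where $\ell/16\le2^{-j}\le\ell/2$ and $|\nabla\zeta_j|\le C/\ell$. Put $U^\sharp=\sum\zeta_jU_j$.

The sum of the equations \eqref{pair} and Lemma \ref{moll} bound $\ell^{-1}(U-U_j)$ and $\nabla(U-U_j)$ on the support of $\zeta_j$. Their difference, convolved with $\vartheta_{2^{-j}}$, bounds $\ell\,\Box U_j$ there. In each case the bound is the norm of $F'$ and $\ell F''$ on an $\ell$-neighbourhood of that support, and these neighbourhoods have bounded overlap. Since $\sum\nabla\zeta_j=0$,
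\[
\Box U^\sharp=\sum_j\zeta_j\Box U_j+\sum_j\nabla_z\zeta_j\cdot\nabla_X(U_j-U),
\]
and the estimate follows.
\end{proof}

\begin{lemma}\label{hardy}
For $0<r<R\le1/2$,
\[
\|\nabla_XU\|_{[r,R]}\le C\big(\|F'\|_{[r/2,2R]}+R\|F''\|_{[r/2,2R]}+\|\nabla_XU\|_{[R,2R]}\big),
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $v$ be smooth with bounded support. The Fourier transform in $X$ turns $\Box$ into $i\xi\cdot\nabla_z$. On each line parallel to $\xi$, the set $|z|\ge r$ has the form $|t|\ge a$, where $|t|\le|z|$. Hardy's inequality
\[
\int_{|t|\ge a}|g|^2\,dt\le4\int_{|t|\ge a}t^2|g'|^2\,dt
\]
therefore gives $\|\nabla_Xv\|\le2\||z|\Box v\|$, with both norms taken over $|z|\ge r$.

Apply this to $v=\chi(|z|)U^\sharp$. Here $U^\sharp$ comes from Lemma \ref{sharp} with $\ell=|z|/10$, and $\chi$ equals one below $R$ and zero above $3R/2$. It remains to note that $\Box(\chi U^\sharp)=\chi\Box U^\sharp+\nabla_z\chi\cdot\nabla_XU^\sharp$.
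\end{proof}

The next estimate uses a weight that is convex in $X$ and concave in $|z|$. Let
\[
0<r\le1/4,\qquad r\le t<t'\le2r,\qquad\theta=(t'-t)/r .
\]
Let $m\ge1$, $A=A_0m$ and $N\ge\max(A,10/\theta)$, where $A_0$ is a large absolute constant. Choose a smooth function $\ell$ of $|z|$ such that $\ell=r/N$ for $|z|\le t'$ and
\[
0\le\ell'\le1/A,\qquad 2\ell\ge r/N+(|z|-t')/A .
\]
Then $r/N\le\ell\le4r/A$ for $|z|\le4r$. Define $\phi(|z|)$ by $\phi'=1/\ell$ and $\phi(t')=0$, and put
\begin{equation}\label{weight}
\psi=\phi(|z|)+\frac m2|X|^2,\qquad w=\frac{r}{N\ell}\,e^\psi,\qquad I=\Big[\frac{t+t'}2,3r\Big],\qquad J=[t,4r].
\end{equation}

\begin{lemma}\label{convex}
With an absolute constant $C$,
\[
N^{-1/2}\|\nabla_XU\|_{w,I}+m^{1/2}\|U\|_{w,I}\le C\big(\|F'\|_{w,J}+\|F''\|_{w,J}+\|\nabla_XU\|_{w,J\setminus I}\big).
\]
\end{lemma}

\begin{proof}
Let $v$ be smooth and supported in $|X|\le6$, $|z|\in J$. Put
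\[
P=\nabla_X-mX,\qquad Q=\nabla_z-\nabla\phi,
\]
so that $e^\psi\Box e^{-\psi}=P\cdot Q$. The components of $P$ and $P^*$ commute with those of $Q$ and $Q^*$. Moreover $[P_j^*,P_k]=2m\delta_{jk}$ and $[Q_j^*,Q_k]=2\partial_j\partial_k\phi$. Hence
\begin{equation}\label{identity}
\|P\cdot Qv\|^2=\|P^*\cdot Q^*v\|^2+2\int\nabla^2\phi\,(P^*v,\overline{P^*v})+2m\|Qv\|^2 .
\end{equation}

Write $\hat z=z/|z|$. The properties of $\ell$ give
\[
\nabla^2\phi\ge\frac1{\ell|z|}I_3-\frac C{A\ell^2}\,\hat z\otimes\hat z .
\]
A direct computation shows that
\[
\ell^{-1}\hat z\cdot P^*v=\tfrac12(P\cdot Q-P^*\cdot Q^*)v+mX\cdot Qv .
\]
So the negative part of the middle term in \eqref{identity} is at most
\[
CA^{-1}\big(\|P\cdot Qv\|^2+\|P^*\cdot Q^*v\|^2+m^2\|Qv\|^2\big),
\]
and it is absorbed when $A_0$ is large. Next,
\[
\|Qv\|^2=\|\nabla_zv\|^2+\int(\ell^{-2}+\Delta\phi)|v|^2\ge\tfrac12\|\ell^{-1}v\|^2 .
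\]
For fixed $z$ we have $\|Pv\|^2=\|P^*v\|^2+6m\|v\|^2$, and $(4N\ell^2)^{-1}\le(\ell|z|)^{-1}\le\ell^{-2}$. We obtain
\[
N^{-1/2}\|\ell^{-1}Pv\|+m^{1/2}\|\ell^{-1}v\|\le C\|P\cdot Qv\| .
\]

Take $v=e^\psi\chi U^\sharp$. Here $\chi(|z|)$ equals one on $I$, is supported in $I'=[t+\theta r/4,7r/2]$, and satisfies $\ell|\nabla\chi|\le C$. The result is
\[
N^{-1/2}\|\nabla_XU^\sharp\|_{w,I}+m^{1/2}\|U^\sharp\|_{w,I}\le C\big(\|\ell\,\Box U^\sharp\|_{w,I'}+\|\nabla_XU^\sharp\|_{w,I'\setminus I}\big).
\]
Since $m\ell\le1$, Lemma \ref{sharp} applies to $w$ and lets us return from $U^\sharp$ to $U$.
\end{proof}

\subsection{The size of the kernel near the diagonal}

We measure regularity in the variable $X$ only. Let $0<h\le1$, and suppose that translations in $X$ of length at most $h$ change $w$ by a bounded factor on $|X|\le8$. For $U$ and $F$ supported in $|X|\le4$, define
\begin{align*}
\tn U_{w,I}&=\|U\|_{w,I}+\sup_{0<|k|\le h}(h/|k|)^s\,\|U(X+k,z)-U(X,z)\|_{w,I},\\
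[F]_{w,I}&=\sup_{0<\varrho\le h}\ \sup_\kappa\ (\varrho/h)^{1-s}\,\|\kappa_\varrho*F\|_{w,I}.
\end{align*}
Here $\kappa$ runs over the functions supported in the unit ball of $\R^3$ with $\|\kappa\|_{C^1}\le1$. We write $\kappa_\varrho=\varrho^{-3}\kappa(\cdot/\varrho)$, and the convolution is in $X$. When $w$ is omitted, $w=1$ and $h=1$. By Lemma \ref{young},
\begin{gather}
h[\nabla_XU]\le C\tn U,\qquad \tn U\le C\big(\|\vartheta_h*U\|+h[\nabla_XU]\big),\label{besov}\\
[WU]\le Ch^{s-1}\|W\|_\W\,\tn U,\label{product}
\end{gather}
for $W\in\W$ depending on either $x$ or $y$.

\begin{proposition}\label{size}
There is a constant $R>0$ such that, for $r_0^{1/2}\le r\le R/2$,
\[
\int_{|X|\le3}\int_{r\le|z|\le2r}|K|^2\,dz\,dX\le Cr^{-3}.
\]
\end{proposition}

\begin{proof}
Let $\chi_0(X)$ equal one on $B_3$ and be supported in $B_4$. Given $\eta$, take $\Theta_1,\Theta_2$ from Lemma \ref{second} and put
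\[
U=\chi_0(X)\,\Theta_2(x)K(x,y)\Theta_1(y),\qquad r_0\le|z|\le1 .
\]
Apply Lemma \ref{second} to each $K_\nu$ in both variables, and commute with the cutoffs. We find that $U$ satisfies \eqref{pair} with
\begin{equation}\label{sources}
F'=W'U+\mathcal E',\qquad F''=W''U+\mathcal E'',\qquad
[\mathcal E']_{[r,1]}+[\mathcal E'']_{[r,1]}\le C_\eta r^{-3/2}
\end{equation}
for $r\ge r_0$. Here $W',W''$ depend on $x$ in the first equation and on $y$ in the second.

To check the last bound, note that the terms with derivatives of the $\chi_\nu$ involve only the differences $K_\nu-K$. They are negligible by Proposition \ref{K}(a) and \eqref{product}. The terms with derivatives of $\chi_0$ are supported where $|x|,|y|\ge5/2$. There $W'=0$, and $|K|\le C|z|^{-3}$ by Proposition \ref{K}(c).

\medskip
\emph{Step 1: polynomial growth.} Take $\eta=1$ and put $n(t)=\tn U_{[t,1]}$. This is finite for $t\ge r_0$, although we have no useful bound for it yet. Let $r_0\le r\le1/4$, and use the weight \eqref{weight} with
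\[
m=C_0N^\beta,\qquad\beta=\frac{1-s}s<1,\qquad h=(mN)^{-1/2}.
\]
For $N$ large we have $A\le N$ and $mh\le1$, so the norms above are available.

Convolution in $X$ commutes with \eqref{pair}. Apply Lemma \ref{convex} to $\kappa_\varrho*U$ and to $\vartheta_h*U$. Since $hN^{1/2}=m^{-1/2}$, \eqref{besov} gives
\[
\tn U_{w,I}\le Cm^{-1/2}\big([F']_{w,J}+[F'']_{w,J}+[\nabla_XU]_{w,J\setminus I}\big).
\]
By \eqref{product}, the terms $W'U$ and $W''U$ contribute at most
\[
Cm^{-1/2}h^{s-1}\tn U_{w,J}=CC_0^{-s/2}\tn U_{w,J}.
\]
Fix $C_0$ so large that the part of this norm coming from $I$ is absorbed.

For $|X|\le6$ the weight satisfies
\[
w\ge N^{-1}\ \text{on }[t',3r],\qquad w\le e^{Cm\log N}\ \text{on }J,\qquad
w\le e^{Cm-N\theta/2}\ \text{on }\Big[t,\frac{t+t'}2\Big].
\]
Passing between the scales $h$ and $1$ in the norms costs a power of $N$. Fix $\beta'\in(\beta,1)$ and put $n_*=n(3r)+r^{-3/2}$. We conclude that
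\begin{equation}\label{gain}
n(t')\le e^{N^{\beta'}}\big(n_*+e^{-N\theta/2}n(t)\big)\qquad\text{for all }N\ge C/\theta .
\end{equation}

Let $t_j=(1+2^{-j})r$ and $b_j=\log(e+n(t_j)/n_*)$. In \eqref{gain} take $t'=t_j$, $t=t_{j+1}$ and $N=C2^jb_{j+1}$. This gives $b_j\le C(2^jb_{j+1})^{\beta'}$, that is,
\[
\log b_j\le C(1+j)+\beta'\log b_{j+1}.
\]
The sequence $b_j$ is bounded because $n(r)<\infty$, and $\beta'<1$. Iteration therefore yields $b_0\le C$, with $C$ independent of $n(r)$. Thus
\[
n(2r)\le C\big(n(3r)+r^{-3/2}\big).
\]
Since $n(1/2)\le C$ by Proposition \ref{K}(b), there is a constant $C_*\ge1$ such that
\begin{equation}\label{poly}
n(r)\le Cr^{-C_*},\qquad r\ge2r_0 .
\end{equation}

\medskip
\emph{Step 2: the sharp exponent.} Changing $\eta$ multiplies $U$ by smooth invertible matrices. So \eqref{poly} holds for every $\eta$ with the same exponent $C_*$, and with a constant depending on $\eta$.

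Put $d(r)=\tn U_{[r,R]}$. As $U$ has bounded support in $X$, Poincar\'e's inequality and \eqref{besov} give $d(r)\le C[\nabla_XU]_{[r,R]}$. Apply Lemma \ref{hardy} to $\kappa_\varrho*U$. Then use \eqref{product}, \eqref{sources}, and Proposition \ref{K}(b) on $[R,2R]$. We get
\[
d(r)\le C_1(\eta+RC_\eta)\,d(r/2)+C_{\eta,R}\,r^{-3/2},\qquad 2r_0\le r<R,
\]
where $C_1$ does not depend on $\eta$ or $R$.

Choose first $\eta$ and then $R$ so that the coefficient of $d(r/2)$ is at most $2^{-2C_*-2}$. Iterate down to a radius between $2r_0$ and $4r_0$, and use \eqref{poly} there. The result is
\[
d(r)\le Cr^{-3/2}+C(r_0/r)^{2C_*+2}r_0^{-C_*}.
\]
The last term is bounded for $r\ge r_0^{1/2}$.
\end{proof}

\subsection{Proof of the log-type estimate}

Fix $r=r_0^{1/2}$. Let $B(x_0,\rho)\subset B_{11/4}$ with $4r\le\rho\le1/4$. Let $u$ solve $L_1u=0$ in $B(x_0,4\rho)$, with $\|u(x_0+\rho\,\cdot)\|_{L^2(B_4)}\le C$. Take a cutoff $\chi$ equal to one on $B(x_0,3\rho/2)$ and supported in $B(x_0,2\rho)$, with $|\nabla\chi|\le C/\rho$. Define
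\[
Su(x)=\int K(x,y)\,\D(\nabla\chi(y))u(y)\,dy,\qquad x\in B(x_0,\rho).
\]
By Proposition \ref{K}(a), $L_2Su$ is negligible. Since $\D(\nabla\chi)u=L_1(\chi u)$, Proposition \ref{K}(c) shows that $Su-u$ is negligible where $|x|\ge2$. The next lemma says that $S$ acts like a multiplication.

\begin{lemma}\label{mult}
There is a $6\times6$ matrix function $T\in L^2(B_{11/4})$, independent of $x_0$, $\rho$ and $u$, such that
\[
\|Su-Tu\|_{L^2(B(x_0,\rho))}\le C(r/\rho)^\alpha .
\]
\end{lemma}

\begin{proof}
Fix $x$. Let $\chi_x(y)=\chi_1((y-x)/r)$, where $\chi_1$ is a fixed cutoff equal to one on $B_1$ and supported in $B_2$. Replacing $\chi$ by $\chi_x$ changes $Su(x)$ by $\int K\,L_1((\chi-\chi_x)u)\,dy$. This is negligible, because $L_{1,y}K$ is negligible on the support of $\chi-\chi_x$.

Write each of the fields $v=E,H$ as $v=\nabla\varphi+v'$, where $y_t=x+t(y-x)$ and
\[
\varphi(y)=\int_0^1(y-x)\cdot v(y_t)\,dt,\qquad v'(y)=-\int_0^1t\,(y-x)\times(\curl v)(y_t)\,dt .
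\]
Collect these into $u'=(E',H')$ and $\Phi=(\varphi_E\nabla\chi_x,\varphi_H\nabla\chi_x)$. Since $\nabla\chi_x\times\nabla\varphi=-\curl(\varphi\nabla\chi_x)$, we have
\[
\D(\nabla\chi_x)u=\D(\nabla\chi_x)u'-\D\Phi=\D(\nabla\chi_x)u'+c_1\Phi-L_1\Phi .
\]
The term $L_1\Phi$ again makes a negligible contribution to the integral.

By Lemma \ref{reg}, the fields $u$ and $\D u=-c_1u$ differ on $B(x,2r)$ from their values at $x$ by $O((r/\rho)^\alpha)$. These values are linear in $u(x)$. Also $|\nabla\chi_x|\,|y-x|\le C$. Hence
\[
\D(\nabla\chi_x)u'+c_1\Phi=\Xi(x,y)u(x)+O\big((r/\rho)^\alpha\big),
\]
where $\Xi$ is a bounded matrix independent of $u$, and all terms are supported in $r\le|z|\le2r$.

Put $T(x)=\int K(x,y)\Xi(x,y)\,dy$. By Proposition \ref{size} and the Cauchy--Schwarz inequality, the function $x\mapsto\int_{r\le|z|\le2r}|K|\,dy$ is bounded in $L^2(B_{11/4})$. The lemma follows.
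\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $\rho_*$ be a small fixed radius, and let $B_*=B(x_*,\rho_*)$ with $|x_*|\le5/2$. Apply Lemma \ref{local} to the six constant unit fields $Z$. By Lemma \ref{reg} and interpolation, the resulting solutions form a matrix $\mathcal U$ that is bounded in $C^\alpha(B_*)$ and satisfies $|\mathcal U-I_6|\le1/2$ there, provided $\rho_*$ is small enough. Define
\[
T_*=(S\mathcal U)\,\mathcal U^{-1}\qquad\text{on }B_* .
\]
By Proposition \ref{K}(b), $T_*$ is bounded in $C^\alpha$. By Lemma \ref{mult},
\begin{equation}\label{TT}
\|T_*-T\|_{L^2(B_*)}\le Cr^\alpha .
\end{equation}

\emph{The blocks of $T_*$ are almost scalar.} Put $\rho_1=r^{1/20}$ and let $x_0\in B(x_*,\rho_*/2)$. Take $u$ from Lemma \ref{local} at scale $\rho_1$, with $Z$ linear. Lemma \ref{mult} and \eqref{TT} give
\[
\|(Su)(x_0+\rho_1\,\cdot)-T_*(x_0)Z\|_{L^2(B_1)}\le C\rho_1^\alpha .
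\]
Since $L_2Su$ is negligible, the rescaled field $(Su)(x_0+\rho_1\,\cdot)$ has curls of size $O(\rho_1)$ in $L^2(B_1)$. Testing against a fixed bump shows that the constant vector $\D(T_*(x_0)Z)$ is $O(\rho_1^\alpha)$.

Thus, for each $3\times3$ block $\mathsf B$ of $T_*(x_0)$ and each bounded trace-free symmetric matrix $\mathsf H$, the antisymmetric part of $\mathsf{BH}$ is $O(\rho_1^\alpha)$. The choices $\mathsf H=e_ie_j^t+e_je_i^t$, $i\ne j$, show that the off-diagonal entries of $\mathsf B$ and the differences of its diagonal entries are $O(\rho_1^\alpha)$. Let $\mathsf T$ be obtained from $T_*$ by replacing each block with $\frac13(\operatorname{tr}\mathsf B)I_3$. Then $\mathsf T$ is bounded in $C^\alpha$ and
\[
|T_*-\mathsf T|\le C\rho_1^\alpha\qquad\text{on }B(x_*,\rho_*/2).
\]

\emph{The matrix $\mathsf T$ is almost constant.} Put $\rho=\rho_1^{\alpha/2}$ and let $x_0\in B(x_*,\rho_*/4)$. Let $\Sigma(E,H)=(H,E)$, so that $\D=\Sigma\,\curl$, with the curl acting on each component. Given a unit vector $u_0\in\mathbb C^6$, let $u=\mathcal U\,\mathcal U(x_0)^{-1}u_0$. Then $u(x_0)=u_0$, and $L_2(T_*u)$ is negligible. Therefore
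\[
\big(\vartheta_\rho*\curl(\mathsf Tu)\big)(x_0)=-\Sigma c_2(x_0)\mathsf T_0u_0+O(\rho^\alpha),\qquad\mathsf T_0=\mathsf T(x_0).
\]
On the other hand,
\[
\mathsf Tu=(\mathsf T-\mathsf T_0)(u-u_0)+(\mathsf T-\mathsf T_0)u_0+\mathsf T_0u .
\]
The first term contributes $O(\rho^{2\alpha-1})$ to the mollified curl. Since $\mathsf T_0$ has scalar blocks, the curl of the last term is $-\mathsf T_0\Sigma c_1u$. Comparing the two computations gives
\[
\nabla(\vartheta_\rho*\mathsf T)(x_0)\times u_0=(\mathsf T\Sigma c_1-\Sigma c_2\mathsf T)(x_0)\,u_0+O(\rho^{2\alpha-1}),
\]
where the cross product is taken block by block.

Each block of the matrix acting on the left is antisymmetric, and each block on the right is scalar. As $u_0$ is arbitrary, both are small:
\begin{equation}\label{end}
|\nabla(\vartheta_\rho*\mathsf T)|+|\mathsf T\Sigma c_1-\Sigma c_2\mathsf T|\le C\rho^{2\alpha-1}\qquad\text{on }B(x_*,\rho_*/4).
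\end{equation}
In particular, $T_*$ is within $C\rho^{2\alpha-1}$ of a constant matrix on this ball.

\emph{Conclusion.} By \eqref{TT}, the constant matrices attached to two centres at distance at most $\rho_*/4$ differ by $O(\rho^{2\alpha-1})$. When $|x_*|=5/2$, the difference $T_*-I_6$ is negligible. A chain of boundedly many balls now shows that $\mathsf T=I_6+O(\rho^{2\alpha-1})$ on $B(x_*,\rho_*/4)$ for every centre $x_*$. The second term in \eqref{end} then gives
\[
\|c_1-c_2\|_\infty\le C\rho^{2\alpha-1}=C\tau^{-\lambda},\qquad\lambda=\frac{\alpha(2\alpha-1)^2}{160}.
\]
Since $\tau=c_0|\log\epsilon|$, this proves Proposition \ref{main}.
\end{proof}

Theorem \ref{th} follows from Lemma \ref{reduce} and Proposition \ref{main}. It is trivial when $\delta$ is bounded below, and when $\delta=0$ we let $\epsilon\to0$. The case $\delta=0$ is the corollary.

\appendix
\section{Appendix}

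\subsection{Interior regularity}

\begin{lemma}\label{reg}
If $u$ is a solution for a medium in a ball $O$ of radius $\rho\le1$, then on the concentric half ball
\[
\sup|u|+\rho^\alpha[u]_{C^\alpha}\le C\rho^{-3/2}\|u\|_{L^2(O)} .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\rho=1$. If $u\in L^k$ with $2\le k<\infty$, then $\curl E\in L^k$. Locally we can then write $E=\nabla\varphi+a$ with $a\in W^{1,k}$, and $\dv(\gamma\nabla\varphi)=-\dv(\gamma a)$. This is a strongly elliptic system with $C^\alpha$ coefficients for the real and imaginary parts of $\varphi$. The interior $L^k$ and Schauder estimates \cite{GM} give $\nabla\varphi\in L^6$ if $a\in L^6$, and $\nabla\varphi\in C^{\alpha'}$ if $a\in C^{\alpha'}$ with $0<\alpha'\le\alpha$. The same holds for $H$. Using $k=2$, $k=6$ and then a large $k$, we obtain successively $u\in L^6$, $u\in C^{1/2}$ and $u\in C^\alpha$, with the corresponding bounds.
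\end{proof}

\subsection{Mollifiers and products}

\begin{lemma}\label{moll}
In $\R^3$ or $\R^6$ one has $f-\vartheta_\varrho*f=\Gamma_\varrho*\Delta f$, where $\Gamma_\varrho$ is supported in the ball of radius $\varrho$. For $j=0,1,2$, convolution with $\nabla^j\Gamma_\varrho$ has norm at most $C\varrho^{2-j}$ on $L^2$. The same holds with any weight whose values at points within distance $\varrho$ are comparable.
\end{lemma}

\begin{proof}
Take $\Gamma_\varrho=\Gamma-\vartheta_\varrho*\Gamma$, where $\Gamma$ is the fundamental solution of $\Delta$. The mean value property gives the support. The Fourier transform is $(\hat\vartheta(\varrho\xi)-1)/|\xi|^2$, which gives the unweighted bounds. For the weighted ones, split the function into pieces supported in cubes of side $\varrho$.
\end{proof}

\begin{lemma}\label{young}
The inequalities \eqref{besov} and \eqref{product} hold. They also hold for functions of $X$ alone, with the uniform norm in place of $\|\cdot\|_{w,I}$.
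\end{lemma}

\begin{proof}
The first inequality in \eqref{besov} holds because $\nabla\kappa$ has mean zero. For the second, note that $\partial_\varrho\vartheta_\varrho=-\dv(X\vartheta)_\varrho$. Integrating in $\varrho$ gives
\[
\|U-\vartheta_\varrho*U\|+\varrho\|\nabla_X\vartheta_\varrho*U\|\le Ch(\varrho/h)^s[\nabla_XU],\qquad\varrho\le h .
\]
Take $\varrho=h$ to bound $\|U\|$, and $\varrho=|k|$ to bound the difference of step $k$.

In \eqref{product} a bounded $W$ is harmless, so let $W=\partial V$ with $\|V\|_{C^s}\le1$. For fixed $z$, the function $V$ is a translate of a $C^s$ function of $X$. Put $V_t=\vartheta_t*V$. For $f$ smooth in $X$,
\[
f\,\partial V=f\,\partial V_t+\partial\big(f(V-V_t)\big)-(V-V_t)\,\partial f .
\]
Hence, for $t\le\varrho\le h$,
\begin{equation}\label{piece}
\|\kappa_\varrho*(f\,\partial V)\|\le Ct^{s-1}\big(\|f\|+t\|\nabla_Xf\|\big).
\end{equation}

Now write
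\[
U=\vartheta_\varrho*U+\int_0^\varrho U_t\,\frac{dt}t,\qquad U_t=-t\,\partial_t(\vartheta_t*U).
\]
The kernel that defines $U_t$ has mean zero, so $\|U_t\|+t\|\nabla_XU_t\|\le C(t/h)^s\tn U$. Apply \eqref{piece} to $\vartheta_\varrho*U$ with $t=\varrho$, and to each $U_t$. Since $2s>1$,
\[
\|\kappa_\varrho*(U\partial V)\|\le C\Big(\varrho^{s-1}+h^{-s}\int_0^\varrho t^{2s-2}\,dt\Big)\tn U\le C\varrho^{s-1}\tn U .
\]
This is \eqref{product}. The convergent integral defines $U\partial V$ for rough $V$ and shows that it depends continuously on both factors.
\end{proof}

\end{document}
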